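\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\lra}{\longrightarrow}
\newcommand{\dra}{\dashrightarrow}
\newcommand{\noi}{\noindent}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\MM}{\mathcal{M}}
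\newcommand{\BB}{\mathcal{B}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\irr}{\textnormal{irr}}
\newcommand{\fibgon}{\textnormal{fib.\,gon}}
\newcommand{\fibgen}{\textnormal{fib.\,genus}}
\newcommand{\mult}{\textnormal{mult}}
\newcommand{\NS}{\textnormal{NS}}
\newcommand{\Pic}{\textnormal{Pic}}
\newcommand{\Sym}{\textnormal{Sym}}
\newcommand{\ple}{\preccurlyeq}

\begin{document}

\title{Degrees of Irrationality of Hyper-K\"ahler Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
\setlength{\parskip}{.1in minus .04in}

\section*{Introduction}

The aim of this paper is to show that hyper-K\"ahler manifolds of a fixed dimension can be arbitrarily far from rational. We prove that the degree of irrationality of a very general polarized manifold of $K3^{[n]}$ type, $n \ge 2$, grows at least like a power of the degree of its polarization. The main tool is an inequality, valid in all dimensions, for the adjoint divisors on the sheets of a primitive covering.

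Recall that the \textit{degree of irrationality} $\irr(X)$ of an $m$-dimensional variety $X$ is the smallest degree of a dominant rational map $X \dra \PP^m$. Following Voisin \cite{Voisin}, one also considers the \textit{fibering gonality} and \textit{fibering genus} of $X$. These are the smallest gonality and genus of the general fibre of a rational fibration of $X$ into irreducible curves.

Positivity of $K_X$, the usual source of lower bounds for such invariants, gives nothing when $K_X = 0$. Bastianelli, De Poi, Ein, Lazarsfeld and Ullery \cite{BDELU} conjectured that $\irr$ is nevertheless unbounded on very general $K3$ surfaces of growing degree, and Ein and Lazarsfeld \cite{EL} proved the corresponding statement for the fibering genus. Some caution is called for, since Chen \cite{Chen} found that very general abelian surfaces have $\irr \le 4$ whatever their degree. We are concerned here with the same problem for hyper-K\"ahler manifolds of dimension $2n \ge 4$. Alzati and Pirola \cite{AP} showed that these satisfy $\irr \ge n+1$, and Voisin \cite{Voisin} and Bai \cite{Bai} bounded the fibering genus from below in terms of $n$ and the transcendental second Betti number. None of these estimates sees the polarization. We refer to \cite{CM} for a survey.

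Our main result concerns maps to an arbitrary target. Denote by $q$ the Beauville--Bogomolov form.

\begin{theoremalpha}\label{ThmA}
Fix $n \ge 2$ and put $\varepsilon = 1/(144n+8)$. There is a constant $c = c(n) > 0$ with the following property. Let $(X,H)$ be very general in any component of the moduli space of primitively polarized hyper-K\"ahler manifolds of $K3^{[n]}$ type with $q(H) = N$. Then every dominant, generically finite rational map $f : X \dra Z$ is either birational or satisfies
\[ \deg f \ \ge \ c \cdot N^{\varepsilon}. \]
\end{theoremalpha}

\noi In other words, $\CC(X)$ has no proper subfields of small index. This applies for instance to rational self-maps of $X$, and it answers the question of unboundedness for all three invariants:

\begin{corollaryalpha}\label{CorB}
There are positive constants $c, C$ depending only on $n$ such that, for $(X,H)$ as above,
\[ c N^{\varepsilon} \le \irr(X) \le C N^n, \qquad \fibgen(X) \ge cN^{\varepsilon}, \qquad \fibgon(X) \ge cN^{\varepsilon/2}. \]
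\end{corollaryalpha}

\noi The exponent is surely far from optimal. We do not treat surfaces, or the other deformation types.

Turning to coverings in general, consider generically finite surjective morphisms
\[ X \overset{f}{\lra} Z \overset{\varphi}{\lra} \PP^m \]
of smooth projective varieties, and let $L$ be the pullback of a hyperplane. On a suitable model of $X$, the adjoint divisor $K_X + (m+2)L$ has a semiample positive part $P$. If $\deg f = k$, then $P$ has $k$ conjugates $P_1, \ldots, P_k$ on the Galois closure of $f$. We say that $f$ is \textit{primitive} if $k \ge 2$ and there is no field strictly between $\CC(Z)$ and $\CC(X)$.

\begin{theoremalpha}\label{ThmC}
Assume that $m \ge 2$ and that $f$ is primitive of degree $k$. There is a constant $C(m)$ such that
\[ C(m)\, k^{36m+3} \cdot P_i \, - \, P_j \]
is pseudoeffective for all $i$ and $j$.
\end{theoremalpha}

\noi The point is that the constant does not depend on $\varphi$ or on the branch divisor of $f$. The proof expands one sheet in terms of another along the ramification divisor, and counts dimensions. It was suggested in dimension two by Kulikov's use of the Hodge index theorem on a fibre product \cite{Kulikov}. Its last step applies Castelnuovo's inequality to quotients of a Galois closure, as is done for curves in \cite{NZ}. That step also invokes a theorem of Kondrat'ev and Trofimov on primitive groups. This theorem affects only the rate of growth, and the unboundedness in Corollary \ref{CorB} is independent of it (Remark \ref{NoKT}).

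For Theorem \ref{ThmA} one may take $f$ primitive. As in Martin's work on abelian surfaces \cite{Martin}, we view $X \times_Z X$ as a self-correspondence acting on cohomology. If $Z$ carries no $2$-form, then Hodge theory makes $f_*H$ divisible by roughly $N$. So $Z$ has a polarization that is very small compared to $H$, and this is incompatible with Theorem \ref{ThmC} when $k$ is small. If $Z$ does carry a $2$-form, we bound its second Chern class and deduce that $f$ would have to be Galois.

The paper is arranged as follows. Theorem \ref{ThmC} is proved in \S 1, and \S 2 collects the properties of a very general $(X,H)$ that we need. The two kinds of target are treated in \S 3 and \S 4, and the latter ends with the proofs of Theorem \ref{ThmA} and Corollary \ref{CorB}. Some open problems appear in \S 5.

All varieties are defined over $\CC$. We write $D \ple D'$ when $D' - D$ is pseudoeffective, and we often use the same letter for a class and its pullbacks. In \S\S 2--4 the letters $c$ and $C$ stand for positive constants that depend only on $n$ and may change from line to line.

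\section{Adjoint divisors on a primitive covering}

This section contains the proof of Theorem \ref{ThmC}. We keep its notation, and set $\psi = \varphi \circ f$ and
\[ W \, = \, K_X + (m+2)L. \]
The divisors $W_Z$ and $W_Y$, on $Z$ and on a smooth cover $Y$ of $X$, are defined in the same way.

\subsection*{Positive parts}
By the vanishing theorems of Grauert--Riemenschneider and Kawamata--Viehweg, the sheaf $\psi_*\omega_X \otimes \OO_{\PP^m}(m+1)$ is $0$-regular, hence globally generated. So $|W|$ defines a birational map, and it has no base component that maps onto a divisor in $\PP^m$.

The section ring of $W$ is finitely generated \cite{BCHM}, and it does not change under blowing up. After passing to a higher model we may therefore write $W = P + E$, where $P$ is a big semiample $\QQ$-divisor and $jE$ is the fixed part of $|jW|$ for all sufficiently divisible $j$. Further blowing up just pulls $P$ back. One has
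\begin{equation}\label{Orth}
W \cdot P^{m-1} = P^m, \qquad h^0(jW) \sim P^m j^m/m!,
\end{equation}
as well as
\begin{equation}\label{Max}
D \ple P \ \text{ whenever $D$ is semiample and $W - D$ is $\QQ$-effective.}
\end{equation}
We choose the models so that $W_Z$ also has a positive part $Q$, and so that the moving part $M$ of $|W|$ is free. Then $M \ple P$ and $f^*Q \ple P$.

Let $G$ be the monodromy group of $f$, acting on $\{1, \ldots, k\}$ with stabilizers $G_i$. Fix a smooth projective $G$-equivariant model $Y$ of the Galois closure on which the sheets are morphisms $a_1, \ldots, a_k : Y \lra X$, and put $P_i = a_i^*P$. We will make repeated use of Siu's inequality \cite[2.2.15]{PAG}: if $A$ is nef and big and $B$ is nef, then
\begin{equation}\label{Siu}
B \ \ple \ m \, \frac{A^{m-1}\cdot B}{A^m} \cdot A .
\end{equation}

\begin{example}[\textbf{An imprimitive covering}]
Let $\Sigma$ be a hyperelliptic curve of genus $g$, and take for $f$ the composition $\Sigma \times \PP^1 \to \PP^1 \times \PP^1 \to \Sym^2 \PP^1 = \PP^2$, which has degree $4$. On the Galois closure $\Sigma \times \Sigma$, the conjugates of $P$ have bidegrees $(2g+6, 4)$ and $(4, 2g+6)$. So Theorem \ref{ThmC} fails without primitivity.
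\end{example}

\subsection*{Expansion along the ramification divisor}
Call a prime divisor $R \subseteq X$ \textit{good} if $f(R)$ is a divisor at whose generic point $\varphi$ is \'etale, and $f$ has ramification index $e \ge 2$ along $R$. The completed local ring $\wh{\OO}_R$ then has a unique automorphism $\tau$ that is trivial on $\wh{\OO}_{Z, f(R)}$ and on the residue field, and that acts on $\mathfrak{m}/\mathfrak{m}^2$ by $\zeta = \exp(2\pi \sqrt{-1}/e)$.

Fix finitely many good divisors $R_\alpha$, all with the same index $e$. Put $\wh{\OO} = \prod_\alpha \wh{\OO}_{R_\alpha}$, with its Jacobson radical $\mathfrak{m}$ and its automorphism $\tau$. Choose $w \in H^0(X,W)$ that vanishes on no $R_\alpha$, and set
\[ A_j \, = \, w^{-j} \cdot H^0(X, jW) \, \subseteq \, \CC(X). \]
These spaces form an increasing multiplicative filtration, and they map injectively to $\wh{\OO}$. The next lemma says that to finite order, products of functions from two sheets are not much more numerous than functions from one.

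\begin{lemma}\label{Approx}
Let $V_j \subseteq \wh{\OO}$ be the span of the products $h \cdot \tau(h')$ with $h, h' \in A_j$. Then for every $b \ge 1$, the image of $V_j$ in $\wh{\OO}/\mathfrak{m}^b$ has dimension at most $h^0(X, lW)$, where
\[ l \, = \, 4e\big(2j + (4e+1)b\big). \]
\end{lemma}

\begin{proof}
Choose general affine coordinates $z_1, \ldots, z_m$ on $\PP^m$. They are regular along each $R_\alpha$, and $z_2, \ldots, z_m$ are algebraically independent there. By Hensel's lemma the algebraic closure of $\CC(z_2, \ldots, z_m)$ in $\wh{\OO}_{R_\alpha}$ is a coefficient field. Let $\kappa \subseteq \wh{\OO}$ be the product of these fields, and write $\ol{h} \in \kappa$ for the constant term of $h \in \wh{\OO}$. Then $\tau$ fixes $\kappa$ and $z_1$, and $z_1 - \ol{z}_1$ has order $e$ along each $R_\alpha$.

Let $J \in H^0(X, K_X + (m+1)L)$ be the Jacobian of $\psi$, and let $z_0 \in H^0(X,L)$ be the equation of the hyperplane at infinity. Set
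\[ y \, = \, z_0J/w \in A_1, \qquad \DD \, = \, y \cdot \partial/\partial z_1 . \]
By Cramer's rule $z_0 J \cdot \partial/\partial z_1$ is a regular section of $T_X \otimes \OO_X(W)$. If $h \in A_j$, then $w^{j+1}dh$ is a regular section of $\Omega^1_X \otimes \OO_X((j+1)W)$. Hence
\[ \DD A_j \ \subseteq \ A_{j+2}. \]
Since $y$ has order $e-1$ along each $R_\alpha$, the derivation $\DD$ is regular there and takes a uniformizer to a unit. Therefore
\[ v \, = \, \DD^{e-2}y \in A_{2e-3} \]
is a uniformizer, and $u = \DD v \in A_{2e-1}$ is a unit. Thus $\wh{\OO} = \kappa[[v]]$, and $\partial_v = u^{-1}\DD$ is differentiation with respect to $v$.

We next invert $u$, keeping track of degrees. Put $B_j = u^{-j}A_{4ej}$. This is again an increasing multiplicative filtration. It satisfies $A_j \subseteq B_j$, and $B_1$ contains $y, v, u$ and $u^{-1}$. The quotient rule gives $\DD B_j \subseteq B_{j+1}$, so that
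\[ \partial_v B_j \ \subseteq \ B_{j+2}. \]
Writing $\ol{B}_j \subseteq \kappa$ for the space of constant terms, define
\[ \MM_j \ = \ \Big\{ \, \sum_{i \ge 0} h_i v^i \ \Big| \ h_i \in \ol{B}_{j + 4ei} \Big\}. \]
Then $\MM_j \MM_{j'} \subseteq \MM_{j+j'}$, and $B_j \subseteq \MM_j$ by Taylor's formula. Let $\mathcal{G}$ be the set of series $v \cdot g$, where $g \in \MM_0$ has non-zero constant term; this term lies in $\ol{B}_0 = \CC$. Give the coefficient of $v^{i+1}$ weight $i$. The coefficients of a composite or an inverse are then weighted homogeneous polynomials in the given ones. So $\mathcal{G}$ is a group under composition, and substituting an element of $\mathcal{G}$ for $v$ preserves each $\MM_j$.

We claim that $\tau(v) \in \mathcal{G}$. The equation $v = (u\partial_v)^{e-2}y$ shows that $y$ has leading term $v^{e-1}/\big((e-1)!\,\ol{u}^{\,e-2}\big)$. As $\partial_v z_1 = y/u$, it follows that
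\[ e!\, \ol{u}^{\,e-1}\,(z_1 - \ol{z}_1) \ = \ v^e g, \qquad g = 1 + \sum_{i \ge 1} g_i v^i. \]
Here $g_i$ is a rational multiple of the constant term of $u^{e-1}\partial_v^{\,e+i-1}(y/u)$. This function lies in $B_{3e+2i-1} \subseteq B_{4ei}$, so $g \in \MM_0$. Hence $\xi = v g^{1/e}$ belongs to $\mathcal{G}$. Now $\xi^e$ is fixed by $\tau$, so $\tau(\xi) = \zeta \xi$. Thus $\tau(v)$ is the composite of $\xi$, multiplication by $\zeta$, and the inverse of $\xi$. This proves the claim.

Consequently $V_j \subseteq \MM_{2j}$. Finally, for any $h \in \wh{\OO}$ one has
\[ \ol{h} \ = \ \sum_{s \ge 0} \frac{(-v)^s}{s!}\, \partial_v^{\,s} h . \]
So modulo $v^b$, an element of $\MM_{2j}$ is a linear combination of functions $v^{i+s}\partial_v^{\,s}h$ with $h \in B_{2j+4ei}$ and $i + s < b$. All of these lie in $B_{2j + (4e+1)b}$, which has dimension $h^0(X, lW)$.
\end{proof}

\subsection*{Comparing two sheets}
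Set $\lambda = (80k^6)^m$.

\begin{proposition}\label{Pair}
There is a $G$-orbit of pairs $(i,j)$, with $i \ne j$, for which $P_j \ple \lambda P_i$ and $P_i \ple \lambda P_j$.
\end{proposition}

\begin{proof}
We measure degrees against $\gamma = (f^*Q)^{m-1}$. Suppose first that $W \cdot \gamma \le 4k\,Q^m = 4(f^*Q)^m$. Then $P \ple 4m\, f^*Q$ by \eqref{Siu}. Since $f^*Q \ple P$, and since the pullback of $Q$ to $Y$ is $G$-invariant, we get $P_j \ple 4m P_i$ for all $i$ and $j$.

Assume henceforth that $W \cdot \gamma > 4k\,Q^m$. Write $W = f^*W_Z + K_{X/Z}$. The first term has degree $kQ^m$ by \eqref{Orth}. The components of $K_{X/Z}$ contracted by $f$ have degree zero. The ramification divisor of $\varphi$ has class $W_Z - L$, so the components lying over it contribute at most $kQ^m$. The remaining components are good, and therefore
\[ \sum_{R \text{ good}} (e_R - 1)\, R \cdot \gamma \ \ge \ \tfrac12\, W \cdot \gamma. \]

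For a good divisor $R$, the inclusion of $\CC(X)$ in the fraction field of $\wh{\OO}_R$ and its composition with $\tau$ are distinct, and they agree on $\CC(Z)$. So they determine a component of $X \times_Z X$ that dominates $Z$ and is not the diagonal. There are fewer than $k$ such components, and fewer than $k$ values of $e_R$. Hence we can find one component $\Gamma$, one index $e$, and good divisors $R_\alpha$ belonging to both, such that
\begin{equation}\label{Large}
\sum_\alpha R_\alpha \cdot \gamma \ \ge \ \frac{W \cdot \gamma}{2k^3}.
\end{equation}

Replace $\Gamma$ by a resolution, with projections $p_1, p_2$ to $X$; these have degree less than $k$. The embedding of $\CC(\Gamma)$ in the fraction field of $\wh{\OO}_{R_\alpha}$ defines a prime divisor $R_\alpha' \subseteq \Gamma$. It maps birationally to $R_\alpha$ under $p_1$, and $p_1$ is unramified along it. The space $V_j$ of Lemma \ref{Approx} is identified with the image of
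\[ H^0(X, jW) \otimes H^0(X, jW) \lra H^0\big(\Gamma, \, j(p_1^*W + p_2^*W)\big). \]
If a non-zero element of $V_j$ lies in $\mathfrak{m}^b$, then the corresponding section vanishes to order $b$ along every $R'_\alpha$. Intersecting with $p_1^*\gamma = p_2^*\gamma$ gives
\[ b \sum_\alpha R_\alpha \cdot \gamma \ < \ 2kj \, W \cdot \gamma , \]
so $b < 4k^4j$ by \eqref{Large}. Thus $V_j$ injects into $\wh{\OO}/\mathfrak{m}^{4k^4j}$, and Lemma \ref{Approx} yields
\[ \dim V_j \ \le \ h^0(X, 80k^6 j\, W). \]

Now let $j$ run through the multiples of a sufficiently divisible $j_0$. Then $V_{j_0}$ is a free subseries of $|j_0(p_1^*P + p_2^*P)|$ that defines a birational morphism, and the $V_j$ are the graded pieces of the coordinate ring of its image. Comparing leading terms, we find
\[ m\,(p_1^*P)^{m-1} \cdot p_2^*P \ \le \ (p_1^*P + p_2^*P)^m \ \le \ \lambda P^m \ \le \ \lambda\, (p_1^*P)^m. \]
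Hence $p_2^*P \ple \lambda\, p_1^*P$ by \eqref{Siu}, and the same holds with the projections interchanged. The pairs $(i,j)$ for which $(a_i,a_j)$ maps $Y$ onto the component $\Gamma$ form the required orbit.
\end{proof}

\subsection*{Proof of Theorem \ref{ThmC}}
The pairs in Proposition \ref{Pair} are the edges of a $G$-invariant graph on $\{1, \ldots, k\}$, which is connected because $G$ is primitive. Let $I$ be the ball of radius $r$ about the vertex $1$, where $r$ is chosen so that $\bigcap_{i \in I} G_i = \{1\}$. Evidently $r = k$ will do. According to Kondrat'ev and Trofimov \cite{KT}, if a group of automorphisms of a finite connected graph is primitive on the vertices, then only the identity fixes a ball of radius $6$ pointwise. So we may take $r = 6$. In any case
\[ P_i \ple \lambda^r P_1 \quad \text{for } i \in I. \]

Let $F \subseteq X$ be the intersection of $m-1$ general members of a free multiple of $P$. By Bertini, $F$ and $F' = a_1^{-1}(F)$ are smooth irreducible curves, and $F' \to F$ is Galois with group $G_1$. For $i \in I$, the curve $F_i = F'/(G_1 \cap G_i)$ has some degree $k_i \le k$ over $F$, and $a_i$ induces a map $F_i \to X$. A general pencil in $|M|$ then gives a map $F_i \to \PP^1$ of degree
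\[ d_i \ = \ \frac{k_i}{|G_1|}\; a_i^*M \cdot F' \ \le \ k\lambda^r\, (P \cdot F). \]
Since $|M|$ is birational, $F_i$ maps birationally to its image in $F \times \PP^1$. By adjunction, $F_i \to F$ therefore has at most $2(k_i-1)d_i$ branch points.

Now $F'$ is the compositum of the $F_i$. So $F' \to F$ has at most $2k^3\lambda^r (P \cdot F)$ branch points, and its ramification divisor has degree at most $2k^3\lambda^r (P_1 \cdot F')$. This degree equals $K_{Y/X} \cdot F'$. For every $j$ we have $P_j \ple a_j^*W \ple W_Y$, and so \eqref{Orth} gives
\[ P_j \cdot F' \ \le \ a_1^*W \cdot F' + K_{Y/X}\cdot F' \ \le \ 3k^3\lambda^r\,(P_1 \cdot F'). \]
The class of $F'$ is a multiple of $P_1^{m-1}$. Thus by \eqref{Siu},
\begin{equation}\label{General}
P_j \ \ple \ 3mk^3\,(80k^6)^{mr} \cdot P_1 .
\end{equation}
Taking $r = 6$ and acting by $G$ proves the Theorem. \qed

\section{Very general hyper-K\"ahler manifolds}

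From now on $(X,H)$ is as in Theorem \ref{ThmA}, $m = 2n$, and $\sigma$ is the symplectic form of $X$. In this section we bound the singularities of divisors on $X$ and the size of its subvarieties of codimension two.

\subsection*{The lattice}
Recall the Fujiki relation $\alpha^{2n} = (2n-1)!!\; q(\alpha)^n$. Since $(X,H)$ is very general, $\Pic(X) = \ZZ H$, and $H^\perp \subseteq H^2(X,\QQ)$ is an irreducible Hodge structure whose only endomorphisms are scalars. Moreover every effective cycle on $X$ deforms to all nearby polarized deformations.

The lattice $H^2(X,\ZZ)$ is isomorphic to
\[ \Lambda \, = \, U^{3} \oplus E_8(-1)^2 \oplus \ZZ\delta, \qquad q(\delta) = 2-2n. \]
Let $e_i, f_i$ be standard bases of the three hyperbolic planes. Define $t$ by $q(H, \Lambda) = t\ZZ$, so that $t \mid 2n-2$. The class of $H/t$ in $\Lambda^\vee/\Lambda$ is that of $d\delta/t$, for some $0 \le d < t$ prime to $t$, and then
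\[ N \, = \, 2t^2 N' - d^2(2n-2) \]
for an integer $N'$. The monodromy group contains all orientation-preserving isometries that act trivially on $\Lambda^\vee/\Lambda$ \cite[\S 9]{Markman}. So by Eichler's criterion \cite[Proposition 3.3]{GHS}, monodromy can take $H$ to
\begin{equation}\label{Eichler}
t\eta + d\delta \qquad \text{for any primitive } \eta \in U^3 \text{ with } q(\eta) = 2N'.
\end{equation}
Taking $\eta = e_1 + N'f_1$, we obtain integral classes $x = e_2+f_2$ and $x' = f_1 + e_2 + f_2$ on $X$ with
\begin{equation}\label{xclass}
q(x) = q(x') = 2, \qquad q(x,H) = 0, \qquad q(x',H) = t.
\end{equation}
The class $x$ is fixed for the rest of the paper.

\subsection*{Divisors}
The next proof is in the spirit of the density theorem of Anan'in and Verbitsky \cite{AV}.

\begin{lemma}\label{Mult}
If $D \in |aH|$, then $\mult_p D \le Ca\sqrt{N}$ at every point $p \in X$.
\end{lemma}

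\begin{proof}
There are finitely many components of the moduli space for each $N$, so we may assume that $N$ is large. By the surjectivity of the period map, there is a marked manifold $X_0$ of $K3^{[n]}$ type on which $e_1 + f_1$ is ample. Put $\omega_0 = (e_1+f_1)/\sqrt2$. By local Torelli and the openness of the K\"ahler condition, every real class $\omega$ near $\omega_0$ is K\"ahler on some small deformation $X_s$ of $X_0$. The K\"ahler forms can be taken uniformly equivalent to a fixed metric. Lelong's monotonicity inequality then provides a constant $C$ such that
\[ \mult_p D \ \le \ C \cdot (D \cdot \omega^{2n-1}) \]
for all effective divisors $D$ on these $X_s$.

Write $N' = a_1^2 + a_2^2 + a_3$, where $a_1 = \lfloor \sqrt{N'} \rfloor$ and $a_2 = \lfloor \sqrt{N' - a_1^2}\rfloor$. Then $a_2$ and $a_3$ are $O(N^{1/4})$. In \eqref{Eichler} take
\[ \eta \ = \ a_1(e_1+f_1) + a_2(e_2+f_2) + e_3 + a_3f_3, \]
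and put $h = t\eta + d\delta$. Then $h/\sqrt{N} \to \omega_0$ as $N \to \infty$. So $h$ is ample on some $X_s$, and divisors in $|ah|$ on $X_s$ satisfy the stated bound.

By construction a parallel transport operator takes $H$ to $h$. It follows that $(X,H)$ and $(X_s,h)$ lie in the same component of the moduli space \cite[Corollary 7.4]{Markman}. For each $a$, the existence of a divisor in $|aH|$ that violates the bound is a closed condition on this irreducible component. Hence there is no such divisor on its very general member.
\end{proof}

\subsection*{Subvarieties of codimension two}
For an irreducible subvariety $S \subseteq X$ of codimension two, set
\[ \ell(S) \, = \, \int_S x^{2n-2}. \]

\begin{lemma}\label{Codim2}
One has $\ell(S) \ge 0$. Furthermore, either $\ell(S) \ge cN$ or $H^{2n-2} \cdot S \ge cN^n$.
\end{lemma}

\begin{proof}
The subalgebra of $H^*(X,\QQ)$ generated by $H^2$ satisfies Poincar\'e duality, and its part of degree four is $\Sym^2H^2$ \cite{V96}. The orthogonal projection of $[S]$ to $\Sym^2 H^2$ is a Hodge class, hence a combination of the square of $H$ and the dual of $q$. By the Fujiki relation there are thus rational numbers $A$ and $B$ such that
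\[ \int_S \alpha^{2n-2} \ = \ A\, q(\alpha)^{n-1} + B\, q(\alpha,H)^2\, q(\alpha)^{n-2} \]
for all $\alpha \in H^2(X,\CC)$. Taking $\alpha = \sigma + \ol{\sigma}$ shows that $A \ge 0$. Taking $\alpha = x$ and $\alpha = x'$ shows that $\ell(S) = 2^{n-1}A$, and that $2^{n-2}t^2B$ is an integer. Also
\[ 0 \ < \ H^{2n-2}\cdot S \ = \ N^{n-1}(A + BN). \]
If $B < 0$ this gives $\ell(S) \ge cN$, and if $B > 0$ it gives $H^{2n-2} \cdot S \ge cN^n$.

It remains to exclude $B = 0$. On every nearby polarized deformation $X_s$ there is an effective cycle $S_s$ of class $[S]$. Consider the hyper-K\"ahler metric on $X_s$ with K\"ahler class $H$. If $B = 0$, then $\int_{S_s}\omega_J^{2n-2}$ takes the same value for the K\"ahler forms $\omega_J$ of all the induced complex structures $J$. By Wirtinger's inequality, $S_s$ is then complex analytic for every $J$ \cite{V95}. As $s$ varies, the periods of these complex structures fill out an open subset of the period domain. So a manifold of $K3^{[n]}$ type with very general period would contain a subvariety of codimension two. But Verbitsky \cite{V98} proved that such a manifold has no proper subvarieties of positive dimension (see also \cite{SV}). Here we use that $n \ge 2$.
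\end{proof}

\section{Coverings, I: targets without $2$-forms}

In this section we apply Theorem \ref{ThmC}.

\begin{proposition}\label{NoForm}
Let $f : X \dra Z$ be a primitive covering of degree $k$, where $Z$ is smooth and projective with $H^{2,0}(Z) = 0$. Then $k \ge cN^{\varepsilon}$.
\end{proposition}

\begin{proof}
We are free to replace $Z$ by higher models. Let $p : \wt{X} \to X$ be a smooth model on which $f$ is a morphism. Let $Y$ be the Galois closure as in \S 1, and write $H_i = a_i^*H$.

\textit{A small polarization on $Z$.} Let $Y_1$ be the normalization of the image of $Y$ in $X^k$. The class $\sum H_i$ is ample and $G$-invariant on $Y_1$, so it descends to an ample $\QQ$-divisor on $Y_1/G$. We may assume that $Z$ dominates $Y_1/G$. Then there is a nef and big $\QQ$-divisor $T$ on $Z$ that pulls back to $\sum H_i$ on $Y$. Pushing forward shows that $T \equiv f_*H$.

Since $H^{2,0}(Z) = 0$, every $\beta \in H_2(Z,\ZZ)$ is a Hodge class. Its transfer $p_*f^!\beta$ is therefore a Hodge class in $H_2(X,\ZZ) = \Lambda^\vee$, that is, an integer multiple of $H/t$. Hence $T \cdot \beta = H \cdot p_*f^!\beta$ is divisible by $N/t$. By the Lefschetz $(1,1)$-theorem,
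\[ T \ \equiv \ \frac{N}{t}\, T' \]
for a nef and big line bundle $T'$ on $Z$.

The series $|K_Z + 2m^2T'|$ is birational \cite{EKL}. So after blowing up we obtain a generically finite morphism $\varphi : Z \to \PP^m$ with $L \ple K_Z + 2m^2T'$. This inequality survives further blowing up, and we choose all the models as in \S 1. Let $P$ be the positive part of $W = K_{\wt X} + (m+2)L$. Now $f^*K_Z \ple K_{\wt X}$, and $K_{\wt X}$ is $p$-exceptional. Therefore on $\wt{X}$,
\begin{equation}\label{Upper}
P \cdot H^{m-1} \ \le \ (m+2)\, L \cdot H^{m-1} \ \le \ 2m^2(m+2)\, T' \cdot H^{m-1} \ \le \ \frac{C}{N}\; T \cdot H^{m-1}.
\end{equation}

\textit{A lower bound for $P$.} Let $D$ be a general member of $|L|$ on $\wt{X}$. Its image $\ol{D}$ lies in $|aH|$ for some $a \ge 1$. By Lemma \ref{Mult} we can take $\theta = c/\sqrt{N}$, rational and at most $1$, so that $(2\theta/a)\ol{D}$ has multiplicity less than $1$ everywhere. The pair $(X, (2\theta/a)\ol{D})$ is then log canonical \cite[9.5.13]{PAG}. Write
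\[ K_{\wt X} = \sum k_E E, \qquad p^*\ol{D} = D + \sum m_E E, \]
the sums being over the exceptional divisors. We get $(2\theta/a)m_E \le k_E + 1 \le 2k_E$. So $K_{\wt X} + (\theta/a)L - \theta H$ is $\QQ$-effective, and hence so is $W - \theta H$. By \eqref{Max},
\[ \theta H \ \ple \ P. \]

\textit{Conclusion.} Theorem \ref{ThmC} now gives, on $Y$,
\[ \theta\, T \ \equiv \ \theta \sum_{j} H_j \ \ple \ \sum_j P_j \ \ple \ Ck^{36m+4}\, P_1 . \]
Intersect with $H_1^{m-1}$ and use \eqref{Upper}. Since $T \cdot H^{m-1} > 0$, the result is $\theta \le Ck^{36m+4}/N$. In other words $k^{72n+4} \ge c\sqrt{N}$.
\end{proof}

\begin{remark}[\textbf{Dependence on group theory}]\label{NoKT}
The theorem of Kondrat'ev and Trofimov rests on the classification of finite simple groups. It was announced in \cite{KT}, with the details appearing in a later series of papers. If one uses \eqref{General} with $r = k$ instead, the same proof gives $k \ge c\log N/\log\log N$ for large $N$. No other part of the paper uses their theorem.
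\end{remark}

\section{Coverings, II: symplectic targets}

When $Z$ carries a $2$-form, $f_*H$ need not be divisible, and a different argument is required. The idea is that $c_2(Z)$ controls the indeterminacy locus of $f$, much as it controls the number of indeterminacy points of a self-map of a $K3$ surface (compare \cite{Dedieu}).

\begin{proposition}\label{Form}
Let $f : X \dra Z$ be dominant and generically finite of degree $k \ge 2$, where $Z$ is smooth and projective with $H^{2,0}(Z) \ne 0$. Then $k \ge cN^{1/3}$.
\end{proposition}

\subsection*{The target}
Under these hypotheses $H^{1,0}(Z) = 0$, and $H^{2,0}(Z)$ is spanned by a form $\sigma_Z$ with $f^*\sigma_Z = \sigma$. In particular $\sigma_Z^n$ is a non-zero section of $K_Z$. On a resolution of $f$, the pullback of $K_Z$ is bounded above by a divisor exceptional over $X$. So $K_Z$ has numerical dimension zero, and $Z$ has a $\QQ$-factorial terminal model $Z_0$ with $K_{Z_0} \equiv 0$ \cite{Druel}. The section $\sigma_Z^n$ cannot vanish on the smooth locus of $Z_0$. Thus $Z_0$ is a primitive symplectic variety in the sense of \cite{BL}, and its singular locus has codimension at least four \cite{Namikawa}. We write $q_0$ for its Beauville--Bogomolov--Fujiki form.

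We take $\pi : Z \to Z_0$ to be a resolution that is an isomorphism over the smooth locus. Let $X^\circ \subseteq X$ be the domain of definition of $f : X \dra Z$. Resolve $f$ by $p : \wt{X} \to X$, an isomorphism over $X^\circ$. Note that $f$ is \'etale on $X^\circ$, because $f^*\sigma_Z$ is non-degenerate there.

\begin{lemma}\label{c2}
There is a class $x_0 \in H^2(Z_0,\ZZ)$ that pulls back to $kx$ on $\wt{X}$. It satisfies $q_0(x_0) > 0$, and
\[ c_2(Z) \cdot x_0^{2n-2} \ \le \ Ck^{2n-1}. \]
\end{lemma}

\begin{proof}
The irreducible Hodge structure $H^\perp$ contains $\sigma$ after complexification, so it lies in $f^*H^2(Z,\QQ)$. Hence $f^*f_*x = kx$, and $f_*x$ is orthogonal to every curve in $Z$. Since $Z_0$ has rational singularities, $f_*x$ restricts to a torsion class on each fibre of $\pi$ \cite[12.1.4]{KM}. These fibres are simply connected \cite{Takayama}, so the restrictions vanish. By the Leray spectral sequence, $f_*x$ comes from a class $x_0 \in H^2(Z_0,\ZZ)$.

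In the same way all of $H^\perp$ descends to $Z_0$, so $b_2(Z_0) \ge 22$. The Fujiki relations on $X$ and $Z_0$ show that $q_0$ is proportional to $q$ on $H^\perp$. The factor is positive, as one sees by evaluating on $\sigma + \ol{\sigma}$. Thus $q_0(x_0) > 0$. Moreover $x_0^{2n} = k^{2n-1}x^{2n} \le Ck^{2n-1}$.

Bakker and Lehn \cite[Theorems 1.1 and 1.2]{BL} prove two facts that we now use. The period map is surjective for locally trivial deformations of a $\QQ$-factorial terminal primitive symplectic variety with $b_2 \ge 5$. And a primitive symplectic variety with a rational $(1,1)$-class of positive square is projective. Choosing a very general period orthogonal to $x_0$, we obtain a locally trivial deformation $Z_1$ of $Z_0$ on which $\pm x_0$ is the class of an ample line bundle $\mathcal{L}$.

The number $c_2(Z) \cdot x_0^{2n-2}$ does not depend on the resolution, because the singular locus has dimension less than $2n-2$. It is invariant under locally trivial deformations, because these admit simultaneous resolutions \cite[\S 4]{BL}. So we may compute it on a resolution of $Z_1$. The canonical divisor of this resolution lies over the singular locus, where $x_0^{2n-2}$ vanishes. By Riemann--Roch, our number is therefore $12(2n-2)!$ times the coefficient of $j^{2n-2}$ in the polynomial $\chi(\mathcal{L}^{j})$. For $j \ge 1$, Kawamata--Viehweg vanishing and Matsusaka's inequality \cite[VI.2.15]{Kollar} give
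\[ 0 \ \le \ \chi(\mathcal{L}^j) \, = \, h^0(\mathcal{L}^j) \ \le \ j^{2n}x_0^{2n} + 2n. \]
Interpolating at $j = 1, \ldots, 2n+1$ bounds every coefficient by $Ck^{2n-1}$.
\end{proof}

\subsection*{The indeterminacy locus}
In what follows, $S$ runs over the components of $X \setminus X^\circ$ that have codimension two in $X$.

\begin{lemma}\label{Indet}
Each $S$ satisfies $\ell(S) \le Ck^2$.
\end{lemma}

\begin{proof}
Let $\BB = f^*T_Z$, a vector bundle on $\wt{X}$. Over $X^\circ$ it is identified with $T_X$ by $df$, so $p_*\BB \subseteq T_X$. Let $\nu_S$ be the sum of the lengths of $T_X/p_*\BB$ and $R^1p_*\BB$ at the generic point of $S$. The higher direct images vanish at this point, since the fibre of $p$ has dimension one.

We claim that $\nu_S \ge 1$. Otherwise $p_*\BB = T_X$ near a general point of $S$. Over a neighborhood of this point we then have a homomorphism $\beta : p^*T_X \to \BB$, and $df = \beta \circ dp$ since the two sides agree generically. So $f$ is constant on the fibres of $p$, and the point lies in $X^\circ$. This is absurd.

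Now apply Grothendieck--Riemann--Roch for $p$ to $p^*T_X - \BB$. In codimension two it reads
\[ \sum_S \nu_S [S] \ = \ p_*\Big( c_2(\BB) - \tfrac12 c_1(\BB)^2 - \tfrac12 c_1(\BB)c_1(\wt{X}) \Big) - c_2(X). \]
Multiply by $x^{2n-2}$. The terms involving $c_1(\BB) = -f^*K_Z$ disappear, because $K_Z$ lies over the singular locus of $Z_0$. The number $c_2(X)\cdot x^{2n-2}$ depends only on $n$. Finally, Lemma \ref{c2} gives
\[ c_2(\BB) \cdot x^{2n-2} \ = \ k^{3-2n}\; c_2(Z) \cdot x_0^{2n-2} \ \le \ Ck^2. \]
So $\sum \nu_S\, \ell(S) \le Ck^2$, and each $\ell(S)$ is non-negative by Lemma \ref{Codim2}.
\end{proof}

\subsection*{Proof of Proposition \ref{Form}}
Assume that $k^3 \le cN$ for a sufficiently small $c$. We will derive a contradiction. By Lemmas \ref{Indet} and \ref{Codim2}, every $S$ satisfies $H^{2n-2}\cdot S \ge cN^n$.

Consider on $\NS(\wt{X})$ the pairing
\[ \langle \alpha, \alpha' \rangle \ = \ \alpha \cdot \alpha' \cdot x^{2n-2}. \]
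By the Fujiki relation, $\langle H,H \rangle$ is a positive constant times $N$. The restriction of the pairing to $f^*\NS(Z)$ has exactly one positive eigenvalue. Indeed, the $\pi$-exceptional divisors lie in its kernel. And $\NS(Z_0)$ is $q_0$-orthogonal to $x_0$, so on $\NS(Z_0)$ the pairing is a positive multiple of $q_0$.

Let $D$ be the pullback to $\wt{X}$ of a very ample divisor on $Z_0$, with $p_*D \sim aH$. Intersecting the images of two general members of $|D|$, we find
\[ p_*(D^2) \ = \ a^2H^2 - \sum_S e_S[S], \qquad e_S \ge 0. \]
The left side is effective. Multiplying by $H^{2n-2}$ therefore gives $\sum e_S \le Ca^2$. Multiplying instead by $x^{2n-2}$, and using Lemma \ref{Indet}, we get
\begin{equation}\label{DD}
\langle D, D \rangle \ \ge \ a^2\big( \langle H,H\rangle - Ck^2 \big) \ > \ 0.
\end{equation}

Put $\Theta = f^*f_*H$, and define the integer $\mu$ by $p_*\Theta \sim \mu H$. Since $x$ is pulled back from a rational class on $Z$, the projection formula yields
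\[ \langle \Theta, D\rangle = k\langle H, D \rangle = ka\langle H,H\rangle, \qquad \langle \Theta,\Theta\rangle = k\langle H, \Theta\rangle = k\mu\langle H,H\rangle. \]
The signature gives $\langle \Theta,\Theta\rangle\langle D,D\rangle \le \langle\Theta,D\rangle^2$. Combined with \eqref{DD}, this shows that
\[ \mu \ \le \ \frac{k}{1 - Ck^2/N} \ < \ k+1 . \]
Thus $\mu \le k$.

Pass now to the Galois closure $Y$, with group $G$ and classes $H_i = a_i^*H$. The difference $a_1^*\Theta - \sum H_i$ is supported on divisors that are contracted by $Y \to Z$. These are also contracted by $p \circ a_1$, since $f$ is \'etale on $X^\circ$. Hence
\[ \sum_{i=1}^k H_i \cdot H_1^{m-1} \ = \ \mu\, H_1^m \ \le \ k\, H_1^m. \]
The $H_i$ are nef and big, and they have the same volume. By the Khovanskii--Teissier inequality each term on the left is at least $H_1^m$, with equality only if $H_i \equiv H_1$ \cite[Theorem D]{BFJ}. So all the $H_i$ are numerically equivalent.

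The maps $p \circ a_i$ therefore have a common Stein factorization $Y \to Y_0$, on which $G$ acts. We obtain finite morphisms
\[ Y_0 \lra X \lra Y_0/G . \]
The second is unramified in codimension one, because $\sigma^n$ vanishes nowhere and descends to $Y_0/G$, where it is regular in codimension one. The same then holds for its Galois closure. By purity and the simple connectivity of $X$, it follows that $Y_0 = X$. So $G$ is a group of order $k$ acting faithfully on $X$. It fixes $H$ and $\sigma$, hence all of $H^2(X,\ZZ)$. But the automorphism group of a manifold of $K3^{[n]}$ type acts faithfully on $H^2$ (\cite[Proposition 10]{Beauville}, \cite[Theorem 2.1]{HT}). This contradicts $k \ge 2$. \qed

\subsection*{Proof of Theorem \ref{ThmA}}
Suppose that $f$ is not birational. Replacing $\CC(Z)$ by a maximal proper subfield of $\CC(X)$ that contains it does not increase the degree, and makes $f$ primitive. Now apply Proposition \ref{NoForm} or Proposition \ref{Form} to a smooth projective model of $Z$. \qed

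\subsection*{Proof of Corollary \ref{CorB}}
The lower bound on $\irr(X)$ is immediate, since $X$ is not rational. The series $|2m^2H|$ is birational \cite{EKL}, and a linear projection then gives the upper bound.

Let $X \dra B$ be a fibration into curves of genus $g$ and gonality $d$. Let $F$ be the smooth model of its generic fibre, a curve over $K = \CC(B)$. As $X$ is not uniruled, $g \ge 1$. If $g = 1$, then $F \to \Pic^2(F)$ has degree $4$. If $g \ge 2$, a canonical pencil maps $F$ to $\PP^1_K$ with degree between $2$ and $2g-2$. In both cases Theorem \ref{ThmA} gives $4g \ge cN^\varepsilon$.

For the gonality we use a standard argument (compare \cite[\S 2]{Poonen}). Consider the subfield of $\ol{K}(F)$ generated by all the functions of degree $d$. It is Galois stable. If it is a proper subfield, it descends to a proper subfield of $\CC(X)$ of index at most $d$, and so $d \ge cN^\varepsilon$. Otherwise, adjoin functions of degree $d$ one at a time. We claim that if the field reached at some stage has degree $b$ over the first one, then its genus is at most $(b-1)^2$. This follows by induction from the Castelnuovo--Severi inequality, since
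\[ a(b-1)^2 + (a-1)(ab-1) \ \le \ (ab-1)^2 . \]
Hence $g \le (d-1)^2$, and $d \ge cN^{\varepsilon/2}$. \qed

\section{Questions and open problems}

We conclude with a few questions raised by these results.

There is a wide gap between the two bounds on $\irr(X)$ in Corollary \ref{CorB}.

\begin{problem}
Find the order of growth of $\irr(X)$ as a function of $N$. Is there a lower bound whose exponent does not depend on $n$?
\end{problem}

\noi The factor $n$ in the denominator of $\varepsilon$ enters in Proposition \ref{Pair}, where a comparison of volumes is converted into a comparison of divisors. So it is natural to ask:

\begin{question}
Does Theorem \ref{ThmC} hold with an exponent of $k$ that is independent of $m$?
\end{question}

The argument in \S 4 uses that a generic manifold of $K3^{[n]}$ type has no subvarieties of codimension two, and no automorphisms acting trivially on $H^2$. The second property fails for generalized Kummer manifolds, and so does Theorem \ref{ThmA} as stated.

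\begin{problem}
For which other deformation types is the degree of irrationality unbounded?
\end{problem}

Finally, our method needs each point of $X$ to lie on a single curve of the family, and it says nothing about covering families in general.

\begin{question}
Is the covering gonality of a very general $(X,H)$ bounded independently of $N$?
\end{question}

\end{document}
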